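\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\cond}{cond}
\DeclareMathOperator{\vol}{vol}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\dd}{\mathrm d}
\newcommand{\defi}[1]{\textsf{#1}}

\begin{document}

\title{Counting mod $3$ Galois representations by conductor}
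\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an asymptotic formula for the number of representations $\Gal_\Q\to\GL_2(\F_3)$ with cyclotomic determinant and bounded conductor.
\end{abstract}

\maketitle

\section{Introduction}

Elliptic curves and modular forms give rise to representations of $\Gal_\Q$ in $\GL_2(\F_\ell)$, and one would like to know how many such representations have conductor at most $X$. The mass heuristic of Bhargava \cite{Bh07} predicts an answer, which Lipnowski \cite{Lip} has used to model the number of elliptic curves of bounded conductor. The question is an instance of the twisted form of Malle's conjecture, made precise by Loughran--Santens \cite{LS}. For $\ell=2$ it amounts to counting cubic fields, which Davenport--Heilbronn \cite{DH} did.

Here we answer the question for $\ell=3$ and cyclotomic determinant. Let $\chi$ be the mod $3$ cyclotomic character. By a \defi{representation} over a field $K$ of characteristic $0$ we mean a continuous homomorphism
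\[ \rho\colon\Gal_K\to\GL_2(\F_3)\quad\text{with}\quad\det\rho=\chi. \]
These are exactly the Galois modules $E[3]$ of elliptic curves over $K$ (see section \ref{sec:setup}). Over $\Q$ we order them by the conductor of Serre \cite{Serre},
\[ \cond(\rho)=\prod_p p^{a_p(\rho)}, \]
where $a_p$ is the Artin exponent for $p\ne3$ and $a_3=0$. We prove the following.

\begin{thm}\label{thm:main}
Among the isomorphism classes of representations over $\Q$ of conductor at most $X$, the number that are surjective is asymptotic to $c_1X\log X$, where
\[ c_1=\frac32\prod_p\Big(1-\frac1p\Big)^2\Big(1+\frac2p+\frac4{p^2}\Big)\approx1.08. \]
The number that are reducible is asymptotic to $c_2X\log X$, where
\[ c_2=\frac{73}{96}\prod_{p\ge5}\Big(1-\frac4{p^3}+\frac3{p^4}\Big)\approx0.73, \]
and there are $O(X^{1/2+\epsilon})$ others.
\end{thm}

The substance of the theorem is its first assertion, which we prove with local conditions (Theorem \ref{thm:local}). The constant $c_1$ is a product of local masses, as the heuristics predict. About $40\%$ of the modules $E[3]$ turn out to be reducible, although curves with reducible $E[3]$ have density zero when ordered by height \cite{Duke}.

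Prescribing local conditions gives a count of systems of Hecke eigenvalues modulo $3$. Write $\omega(N)$ for the number of primes dividing $N$.

\begin{cor}\label{cor:hecke}
Let $r(N)$ be the number of isomorphism classes of irreducible representations of conductor $N$ that arise from a newform of weight $2$ on $\Gamma_0(N)$. Summing over squarefree $N\le X$ prime to $3$, we have $\sum r(N)\sim\frac23\sum2^{\omega(N)}$.
\end{cor}

A surjective representation cuts out a quartic field whose discriminant is $-3$ times a square. Such fields are too sparse to be seen in Bhargava's count of quartic fields \cite{Bh05}. Class field theory and the bound of \cite{BSTTTZ} for $2$-torsion in cubic class groups give $O(X^{1.56})$ representations, and we know of no earlier determination of the true exponent. For the similar problem of counting $A_4$-quartic fields, Loughran--Paterson \cite{LP} have proved a lower bound of the predicted order. Counting curves is no substitute, because a representation need not come from a curve of the same conductor away from $3$ \cite{Cal}.

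We parametrize representations, up to twist, by binary quartic forms with invariant $I=0$. Ruth \cite{Ruth} and Alp\"oge \cite{Alp} counted such forms by the size of the other invariant $J$, combining the circle method with the averaging method of \cite{Bh05,BS}, and we use both tools. The conductor is a different ordering: typically $J=m^2n$, while the conductor is $mn$. An outer automorphism exchanges $m$ and $n$, so we may assume $m\le n$; we borrow this device from the count of $D_4$-fields by Altu\u g--Shankar--Varma--Wilson \cite{ASVW}. The forms with given $m$ lie in about $m$ lattices, each contributing only about $n/m$ points. To control these lattices all the way to $m=n$, we write each quartic as the Jacobian of two binary cubics whose discriminants are divisible by $m$.

\subsection*{Contents}
Section \ref{sec:setup} gives the parametrization. In section \ref{sec:upper} we prove an upper bound that loses less than one logarithm, which suffices when $m$ is close to $n$. Section \ref{sec:asymp} gives an asymptotic for forms in the remaining range, and section \ref{sec:sieve} passes from forms to representations. The constants are evaluated in section \ref{sec:const}.

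\section{Setup}\label{sec:setup}

This section translates the problem into one about quartic forms. Throughout, $m\sim M$ for an integer variable means $M\le m<2M$, the function $\sigma$ is the sum of divisors, and $C$ is an absolute constant that may change from line to line.

The projectivization of a representation over $K$ takes values in $\PGL_2(\F_3)\simeq S_4$. We call its $A_4$-conjugacy class $\xi$ simply a \defi{class} over $K$. Let $\Gamma(\xi)$ be the centralizer of its image in $A_4$, and let $\xi^*$ be its conjugate by an odd permutation. We say that $\xi$ is \defi{rootless} if its image has no fixed point, and \defi{surjective} if its image is $S_4$. Since $\GL_2(\F_3)\to S_4$ does not split, every lift of a surjective class is surjective.

A binary quartic form
\[ g=a_0x^4+4a_1x^3y+6a_2x^2y^2+4a_3xy^3+a_4y^4 \]
is called integral, or primitive, if the vector $(a_i)$ is. The group $G=\PGL_2$ acts by $\gamma g(x,y)=g((x,y)\gamma)/\det(\gamma)^2$, with invariants
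\[ I=a_0a_4-4a_1a_3+3a_2^2,\qquad J=a_0a_2a_4+2a_1a_2a_3-a_0a_3^2-a_1^2a_4-a_2^3. \]
The discriminant is $256(I^3-27J^2)$. Let $U$ be the variety defined by $I=0$ and $J\ne0$. It consists of the forms whose roots are distinct and have cross-ratio a primitive sixth root of unity. It contains the $3$-division polynomial
\[ \psi_{A,B}=3x^4+6Ax^2y^2+12Bxy^3-A^2y^4 \]
of each elliptic curve $y^2=x^3+Ax+B$, and $J(\psi_{A,B})=-(4A^3+27B^2)$.

\begin{prop}\label{prop:param}
There is a bijection, compatible with extension of $K$, between classes over $K$ and orbits of $K^\times\times G(K)$ on $U(K)$. For a form in the orbit of $\xi$, the Galois action on the roots is given by $\xi$, and the stabilizer is isomorphic to $\Gamma(\xi)$.
\end{prop}

\begin{proof}
Fix an elliptic curve $E_0$ over $\Q$, with representation $\rho_0$ and $3$-division polynomial $g_0$. The group $G(\overline K)$ is transitive on $U(\overline K)/\overline K^\times$, and the stabilizer $\Gamma$ of $g_0$ acts on the roots as $A_4$. The roots correspond to the lines in $E_0[3]$, so $\Gamma\simeq\PSL(E_0[3])$ as groups with Galois action. Both $\SL(E_0[3])$ and the preimage of $\Gamma$ in $\SL_2(\overline K)$ are the nonsplit central extension of $A_4$ by $\pm1$. This extension is unique up to a unique isomorphism, as $\Hom(A_4,\pm1)$ is trivial. So these two groups are also isomorphic with their Galois actions.

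The orbits correspond to the kernel of $H^1(K,\Gamma)\to H^1(K,G)\subseteq\Br K$, which is therefore the image of $H^1(K,\SL(E_0[3]))$. Multiplying cocycles by $\rho_0$ identifies this image with the set of classes. The assertions on roots and stabilizers follow by twisting.
\end{proof}

We can move any $g\in U(K)$ so that $a_0=3$ and $a_1=0$, and it then equals some $\psi_{A,B}$. Thus every representation is a quadratic twist of some $E[3]$, and so is itself of this form. This fact is well known \cite{LR}.

Now let $p\ge5$, with valuation $v$. The cosets $G(\Z_p)\gamma$ in $G(\Q_p)$ are the vertices of the Bruhat--Tits tree, whose edges we give length $1$.

\begin{lem}\label{lem:tree}
Let $g\in U(\Q_p)$ have class $\xi$.
\begin{enumerate}
\item[(a)] There is a point $z$ of the tree, possibly inside an edge, with the following property. If $g'$ is a primitive multiple of $\gamma g$, and $\delta$ is the distance from $G(\Z_p)\gamma$ to $z$, then
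\[ v(J(g'))=3(\delta+r). \]
Here $r=0$ unless $g'$ is a multiple of a fourth power modulo $p$, in which case $r\in\frac12\Z\cup\frac13\Z$ and $\frac13\le r\le\delta$.
\item[(b)] At a vertex nearest to $z$, the pair $(\delta,r)$ is $(0,0)$, $(\frac13,0)$, $(\frac13,\frac13)$ or $(\frac12,\frac12)$. We say accordingly that $\xi$ has \defi{type} $0$, $1$, $2$ or $3$. The image of inertia under $\xi$ then has order $1$, $3$, $3$ or $2$.
\item[(c)] The involution $\xi\mapsto\xi^*$ exchanges types $1$ and $2$.
\end{enumerate}
\end{lem}

\begin{proof}
All cross-ratios of the roots are units. So in the tree of discs of $\overline\Q_p$, every three of the roots have the same median $z$, and $z$ depends equivariantly on $g$. Some point of $\PP^1(\F_p)$ is not a root of $g'$, so after applying $\Z_p^\times\times G(\Z_p)$ we have $g'=\psi_{A,B}$ with $A,B\in\Z_p$. Put $r=\min(v(A)/2,v(B)/3)$.

After dividing the roots by $p^r$, the reduction of the form is either separable or equal to $3(x-uy)^3(x+3uy)$ with $u\ne0$. Hence three of the six differences of roots have valuation $r$, and the other three have a common valuation $\delta\ge r$. The discriminant gives $v(J(g'))=3(\delta+r)$. In this coordinate $z$ is a disc of radius $p^{-\delta}$ inside the unit disc. It contains a Galois stable set of three or four roots, and hence their mean, which lies in $\Q_p$. So $z$ is on the tree of $\Q_p$, at distance $\delta$ from our vertex. This proves (a).

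The list in (b) follows from (a) and $\delta\le\frac12$. Inertia is tame, so its image is a cyclic subgroup of $A_4$, of order $e\le3$. We have $e\delta\in\Z$, and $e=1$ if the reduction is separable. This proves (b).

Over the maximal unramified extension of $\Q_p$ there are two classes with $e=3$, one for each conjugacy class of $3$-cycles in $A_4$, and the involution exchanges them. The residue $v(J)\bmod3$ is an invariant of the class over that field. Types $1$ and $2$ both occur, for $4x^3y+py^4$ and $x^4+4pxy^3$, so this residue distinguishes the two classes. This proves (c).
\end{proof}

For a class $\xi$ over $\Q$, let $n_i=n_i(\xi)$, for $i=1,2,3$, be the product of the primes $p\ge5$ at which $\xi$ has type $i$. Up to cubes and powers of $2$ and $3$, we have $J=n_1n_2^2$.

For $m$ squarefree and prime to $6$, consider the lattice of integral quartics with
\[ m\mid a_1,a_2,a_3\quad\text{and}\quad m^2\mid a_4. \]
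It is preserved by the stabilizer in $\GL_2(\Z)$ of $(0:1)\in\PP^1(\Z/m\Z)$. So it has one translate $\Lambda_{m,t}$ for each of the $\sigma(m)$ points $t\in\PP^1(\Z/m\Z)$. Both $I/m^2$ and $J/m^2$ are integral polynomials on $\Lambda_{m,t}$. A primitive form with $I=0$ lies in some $\Lambda_{p,t}$ exactly when it is a multiple of a fourth power modulo $p$, and $t$ is then its root. A \defi{triple} is a tuple $(g,m,t)$ with $g\in\Lambda_{m,t}\cap U$.

A class contains many triples, which we can enumerate one prime at a time. Fix $g\in U(\Q_p)$. A \defi{local datum} consists of
\begin{itemize}
\item a pair $(\lambda,\gamma)\in\Q_p^\times\times G(\Q_p)$ such that $g'=\lambda\gamma g$ is integral,
\item an exponent $u\in\{0,1\}$, playing the role of $v(m)$, and
\item if $u=1$, a point $t$ with $g'\in\Lambda_{p,t}\otimes\Z_p$,
\end{itemize}
all up to the action of $\Z_p^\times\times G(\Z_p)$. Its \defi{weight} is $v(J(g'))-u$. From now on, $s=19/20$.

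\begin{lem}\label{lem:data}
For types $0$, $1$, $2$ there is exactly one local datum of weight at most $1$. Its form is primitive, and $(u,\text{weight})$ is $(0,0)$, $(0,1)$, $(1,1)$ respectively. For type $3$ there is none. Moreover,
\[ \sum_{\text{data}}p^{-s\cdot\text{weight}}=
\begin{cases}1+O(p^{-3/2}),&\text{for type }0;\\ p^{-s}+O(p^{-2s}),&\text{for types }1,2;\\ O(p^{-2s}),&\text{for type }3.\end{cases} \]
\end{lem}

\begin{proof}
Write $g'=p^kg''$ with $g''$ primitive. The weight is $3\delta+3k+3r-u$. If $u=1$ then $k\ge1$ or $r\ge\frac13$. So the weight is at least $3\delta$, and at least $3\delta+3k-1$. Weight at most $1$ thus forces $k=0$ and $\delta\le\frac13$, and the first assertions follow from Lemma \ref{lem:tree}(b).

There is at most one choice of $t$ if $k=0$. There are at most four if $k=1$, since $t$ must be a root of $g''$, and there are $p+1$ if $k\ge2$. Hence one vertex contributes $O(p^{-3s\delta})$, and its data of weight at least $2$ contribute $O(p^{-2s})$. At most two vertices have $\delta<1$, and at most $2p^{\lfloor\delta\rfloor}$ lie at any given distance $\delta$. In the three cases, the vertices with $\delta\ge1$ begin at distance $1$, $\frac43$, $\frac32$. They therefore contribute $O(p^{1-3s})$, $O(p^{1-4s})$, $O(p^{1-9s/2})$.
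\end{proof}

Since $G$ has class number one, cosets chosen at all primes (almost all trivial) come from a single element of $\Q_{>0}\times G(\Q)$, unique up to $G(\Z)$.

\section{An upper bound}\label{sec:upper}

Our goal in this section is the following estimate. What matters is that the exponent of the logarithm is less than $1$.

\begin{thm}\label{thm:upper}
For $M,N,q\ge1$, the number of classes over $\Q$ with $n_1\sim N$, $n_2\sim M$ and $n_3=q$ is
\[ \ll4^{\omega(q)}MN(\log2MN)^{3/5}. \]
\end{thm}

We first fix measures. Let $\mu_\infty$ and $\mu_p$ be the measures on the cone $I=0$ given by the Leray form $\Omega=\dd a_0\cdots\dd a_4/\dd I$. The form $\Omega/J$ on $U$ is invariant under $\mathbb G_m\times G$. It therefore pulls back under every orbit map to the same form $\lambda^{-1}\dd\lambda\wedge\Omega_G$, where $\Omega_G$ is an invariant form on $G$ over $\Q$. We use the Haar measures given by $\Omega_G$.

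Let $\cF$ be the standard fundamental domain for $G(\Z)\backslash G(\R)$, lifted to $\SL_2(\R)$. The Tamagawa number of $G$ is $2$, so
\begin{equation}\label{eq:tam}
\vol(\cF)\prod_p\vol G(\Z_p)=2.
\end{equation}
There is one class over $\R$, and it has $|\Gamma|=2$. Choose a smooth, compactly supported function $w_0\ge0$ on real quartics such that $\int_{G(\R)}w_0(\gamma g)\,\dd\gamma=1$ when $I(g)=0$ and $J(g)=1$. For $J(g)>0$ put $w(g)=w_0(g/J(g)^{1/3})$. Then for $g\in U(\R)$ with $J(g)>0$,
\begin{equation}\label{eq:unfold}
\int_\cF\sum_{\gamma\in G(\Z)}w(h^{-1}\gamma g)\,\dd h=1.
\end{equation}

Fix Euclidean norms on binary forms, and put $\|f\|_h=\|h^{-1}f\|$ for $h\in\cF$. Reduction theory gives a parameter $\tau=\tau(h)\ge1$ such that
\begin{equation}\label{eq:siegel}
\Big\|\sum_if_ix^{k-i}y^i\Big\|_h\asymp\max_i|f_i|\tau^{k-2i}\qquad\text{and}\qquad\vol\{h\in\cF:\tau\ge T\}\ll T^{-2}.
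\end{equation}

Now we bring in binary cubics $f=f_0x^3+f_1x^2y+f_2xy^2+f_3y^3$, with discriminant $D(f)$. For two cubics $f,f'$ write $[ij]=f_if_j'-f_jf_i'$. The pairing $\langle f,f'\rangle=3[03]-[12]$ is symplectic and $\SL_2$-invariant, and
\begin{equation}\label{eq:jac}
\tfrac13(f_xf'_y-f_yf'_x)=[01]x^4+2[02]x^3y+(3[03]+[12])x^2y^2+2[13]xy^3+[23]y^4.
\end{equation}
Let $L_{m,t}$ be the lattice of integral cubics that vanish to order $2$ at $t$ modulo $m$; for $t=(0:1)$ this means $m\mid f_2,f_3$. It has index $m^2$, and $m\mid D(f)$ for all $f\in L_{m,t}$. The pairing $\langle\ ,\ \rangle/m$ is integral on $L_{m,t}$, with elementary divisors $1,1,3,3$. The equivariant map
\begin{equation}\label{eq:wedge}
g\mapsto([01],[02],[03],[12],[13],[23])=(a_0,2a_1,a_2,3a_2,2a_3,a_4)
\end{equation}
embeds $\Lambda_{m,t}$ in $\bigwedge^2L_{m,t}$, and it turns $I=0$ into the Pl\"ucker relation.

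\begin{lem}\label{lem:lines}
Let $R\gg m$. The number of $g\in\Lambda_{m,t}$ with $I(g)=0$ and $0<\|g\|_h\le R$ is
\[ \ll\frac{R^2}m\sum_f\frac1{\|f\|_h^2}, \]
where $f$ runs over the nonzero elements of $L_{m,t}$ with $\|f\|_h^2\ll R$. If we count only primitive $g$ without a rational root, we may restrict to $f$ with $D(f)\ne0$ and content prime to $m$.
\end{lem}

\begin{proof}
Under \eqref{eq:wedge} we have $g=k\,f\wedge f'$, where $k\ge1$ is an integer and $f,f'$ is a reduced basis of a primitive Lagrangian sublattice of $L_{m,t}$, with $f$ shortest. Thus $k\|f\|_h^2\ll R$.

Fix $f$ and $k$. The functional $\langle f,\cdot\rangle$ has norm $\asymp\|f\|_h$ and maps $L_{m,t}$ onto $m\Z$ or $3m\Z$. So its kernel $f^\perp$ has covolume $\asymp m\|f\|_h$, and the planar lattice $f^\perp/\Z f$ has covolume $\asymp m$. The image of $f'$ there is primitive, has length $\ll R/(k\|f\|_h)$, and determines $g$. There are $\ll1+R^2/(k^2m\|f\|_h^2)$ such vectors. Summing over $k\ll R/\|f\|_h^2$ and using $R\gg m$ gives the bound.

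A prime dividing both $m$ and the content of $f$ divides $g$. If $D(f)=0$, then $f$ has a rational multiple root, which is a root of $g$ by \eqref{eq:jac}.
\end{proof}

We must therefore count divisors of $D(f)$ of a given size. Following Hooley \cite{Hoo}, for $D\ne0$ let $\Delta(D)$ be the maximum over $M$ of the number of squarefree $m\sim M$ dividing $D$.

\begin{lem}\label{lem:delta}
Let $R\ge2$, and let $\mathcal B\subseteq[-R,R]^4$ be a box with sides $\gg R^{1/10}$. Summing over integral $f\in\mathcal B$ with $D(f)\ne0$, we have
\[ \sum4^{\omega(D(f))}\ll\vol(\mathcal B)(\log R)^{O(1)}\quad\text{and}\quad\sum\Delta(D(f))\ll\vol(\mathcal B)(\log R)^{3/5}. \]
\end{lem}

\begin{proof}
We may assume $R$ is large. Put $\cL=\log R$, and let $\E$ denote the sum divided by $\vol(\mathcal B)$. For squarefree $d\le R^{1/10}$ we have $\E\,1_{d\mid D}\ll\prod_{p\mid d}(p^{-1}+p^{-2})$.

Let $\omega_{\mathcal P}$ count the prime factors of $D$ in a set $\mathcal P$. As in Landreau \cite{Lan}, we note that the $\lfloor\omega_{\mathcal P}/50\rfloor$ smallest of them have product at most $|D|^{1/50}\le R^{1/10}$. So for fixed $A\ge1$,
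\begin{equation}\label{eq:landreau}
\E\,A^{\omega_{\mathcal P}}\ll_A\exp\Big(A^{50}\sum_{p\in\mathcal P,\ p\le R}\frac1p\Big).
\end{equation}
In particular $\E\,4^{\omega(D)}\ll\cL^c$ with $c=4^{50}$, which is the first claim.

For the second, we use $\Delta(D)\le2^{\omega(D)}$ to discard two sets. The forms with $\omega(D)>2c\log\cL$ contribute at most $2^{-2c\log\cL}\,\E\,4^{\omega(D)}\ll1$. Next let $z=R^{1/(\log\cL)^2}$ and $\mathcal P=\{p>z\}$. By \eqref{eq:landreau}, the forms with $\omega_{\mathcal P}>\frac1{10}\log\cL$ have proportion $\ll_A(\log\cL)^{O_A(1)}\cL^{-(\log A)/10}$. Taking $A$ large, the Cauchy--Schwarz inequality shows that they too contribute $O(1)$.

For each remaining form, let $D_1$ be the product of the primes $p\le z$ dividing $D$. Then $D_1\le z^{2c\log\cL}\le R^{1/10}$ and $\Delta(D)\le\cL^{1/10}\Delta(D_1)$. Majorizing an interval by a Fej\'er kernel, and using $x\le1+x^2/4$, we get
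\[ \Delta(D_1)\ll\int_0^1\prod_{p\mid D_1}|1+p^{i\theta}|\,\dd\theta\le\int_0^1\sum_{d\mid D_1}\prod_{p\mid d}\frac{1+\cos(\theta\log p)}2\,\dd\theta. \]
Every $d$ here is at most $R^{1/10}$, so the mean of the right side is
\[ \ll\int_0^1\exp\Big(\sum_{p\le R}\frac{1+\cos(\theta\log p)}{2p}\Big)\dd\theta\ll\cL^{1/2}\int_0^1|\zeta(1+\cL^{-1}+i\theta)|^{1/2}\,\dd\theta\ll\cL^{1/2}.\qedhere \]
\end{proof}

\begin{prop}\label{prop:crude}
Let $R\ge2$, $R\gg M\ge1$ and $T\ge1$. Let $Q(h)$ be the number of triples with $m\sim M$ and $\|g\|_h\le R$ for which $g$ is primitive and has no rational root. Then
\[ \int_{h\in\cF,\ \tau\ge T}Q(h)\,\dd h\ll\frac{R^3}M\Big(\frac{(\log R)^{3/5}}{T^2}+R^{-1/11}\Big). \]
\end{prop}

\begin{proof}
A cubic with content prime to $m$ lies in $L_{m,t}$ for at most one $t$. So Lemma \ref{lem:lines} gives
\[ Q(h)\ll\frac{R^2}M\sum_{\substack{\|f\|_h^2\ll R\\ D(f)\ne0}}\frac{\Delta(D(f))}{\|f\|_h^2}. \]
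As $a_0\ne0$, we may assume $\tau\ll R^{1/4}$ by \eqref{eq:siegel}. Consider a dyadic range $\|f\|_h\asymp F$. Since $D(f)\ne0$ forces $(f_0,f_1)\ne0$, we have $\tau\ll F$, and the range contains $O(F^4+F^3\tau^3)$ cubics.

If $F\ge R^{1/4}$ and $\tau\le R^{1/20}$, then Lemma \ref{lem:delta} applies, and the range contributes $O(F^2(\log R)^{3/5})$ to the sum. Adding over $F$ and integrating gives $O(RT^{-2}(\log R)^{3/5})$. In the other cases we use $\Delta\ll R^\epsilon$. The terms $F^2$ then give $O(R^{1/2+\epsilon}+R^{9/10+\epsilon})$, and the terms $F\tau^3$ give $O(R^{3/4+\epsilon})$.
\end{proof}

Primes of type $3$ are handled by Galois cohomology. For $j\ge1$ cubefree, let $\nu(j,q)$ be the number of classes with $J\in j\Q^{\times3}$ and $n_3=q$. Let $\nu_0(j)$ be the number of rootless classes counted by $\nu(j,1)$.

\begin{lem}\label{lem:cft}
We have $\nu(j,q)\ll4^{\omega(q)}(1+\nu_0(j))$.
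\end{lem}

\begin{proof}
The form $g_j=4x^3y-jy^4$ has $J=j$ and a rational root. The substitution $x\mapsto\zeta_3x$ multiplies it by a primitive cube root of unity. Hence the locus $J=j$ in $U$ is a single geometric $G$-orbit, and the stabilizer $H\subset G$ of $g_j$ is a Klein four-group acting simply transitively on the roots. The classes with $J\in j\Q^{\times3}$ are the $G(\Q)$-orbits on this locus, so they correspond to the kernel of $H^1(\Q,H)\to\Br\Q$. The roots of the form attached to an element of this kernel make up the corresponding $H$-torsor. So nonzero elements give rootless classes.

Let $p\ge5$. If $p\mid j$, then inertia acts on $H$ with order $3$, and $H^1(\Q_p,H)=0$. If $p\nmid j$, then $H$ extends to a finite \'etale subgroup of $G$ over $\Z_p$. In that case unramified elements die in $\Br\Q_p$, and a class has type $0$ exactly when its element is unramified.

Let $\mathcal S\subseteq H^1(\Q,H)$ be the group of elements that are trivial at $2,3,\infty$ and unramified elsewhere. They die in the Brauer group of every completion, hence in $\Br\Q$. So $|\mathcal S|\le1+\nu_0(j)$. The classes counted by $\nu(j,q)$ lie in the group of elements unramified at all primes not dividing $6q$, and $\mathcal S$ has index $\ll4^{\omega(q)}$ in that group.
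\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{thm:upper}}]
There are $O(MN)$ relevant values of $j$. By Lemma \ref{lem:cft} it is therefore enough to count rootless classes with $n_3=1$, and by Lemma \ref{lem:tree}(c) we may assume $M\le N$. In each class, take the local datum of weight at most $1$ at every $p\ge5$. At $2$ and $3$, take a fixed primitive representative of each of the finitely many local classes. This gives a triple $(g,n_2,t)$ with $g$ primitive and $0<J(g)\asymp M^2N$. Stabilizers have bounded order, so by \eqref{eq:unfold} the number of classes is $\ll\int_\cF Q(h)\,\dd h$ with $R^3\asymp M^2N$. Now apply Proposition \ref{prop:crude}.
\end{proof}

For the rest of the paper, put
\[ Z=Z(X)=\exp\big((\log X)^{1/10}\big). \]
The following consequence will dispose of large primes in the sieve.

\begin{cor}\label{cor:tail}
Let $\Psi(\xi)=\prod_{p\mid n_1n_2}(p^{-s}+Cp^{-2s})\prod_{p\mid n_3}Cp^{-2s}$. Then
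\[ X^s\sum_{\xi:\ n_1n_2\ll X/Z}\Psi(\xi)\ll X. \]
\end{cor}

\begin{proof}
Since $n_1n_2$ has $O(\log X)$ prime factors, we have $\prod_{p\mid n_1n_2}(1+Cp^{-s})\le\exp(O((\log X)^{1/20}))=Z^{o(1)}$. The series $\sum_q(4C)^{\omega(q)}q^{-2s}$ converges. So Theorem \ref{thm:upper} bounds the left side by $X^s(X/Z)^{1-s}Z^{o(1)}$.
\end{proof}

\section{An asymptotic}\label{sec:asymp}

We now count triples in the range where $m$ is somewhat smaller than $X^{1/2}$.

Fix $P\ge3$, and a class $\xi_p$ over $\Q_p$ for each $p\le P$. Put
\begin{equation}\label{eq:kappa}
\kappa=\frac13\prod_{p\le P}\frac{(1-1/p)^2}{|\Gamma(\xi_p)|}.
\end{equation}
Choose a primitive form $g_p$ in each $\xi_p$, and put $j=\prod_{p\le P}|J(g_p)|_p^{-1}$. Write $K_p=\Z_p^\times\times G(\Z_p)$. Let $\phi_p$ be the indicator function of $K_pg_p$, divided by the number of cosets $K_p(\lambda,\gamma)$ that carry $g_p$ into this set. By our choice of measures,
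\begin{equation}\label{eq:phip}
\int\phi_p\,\dd\mu_p=|j|_p\,\frac{(1-1/p)\vol G(\Z_p)}{|\Gamma(\xi_p)|}.
\end{equation}
Let $\phi=\prod_{p\le P}\phi_p$. From now on we consider only triples with $J(g)>0$ and $\phi(g)\ne0$ for which $m$ has no prime factor up to $P$. For these we define the positive integer $n$ by
\[ J(g)=jm^2n. \]

Fix a smooth function $\beta\ge0$ of compact support in $(0,\infty)$, with integral $\widehat\beta>0$. Let $Y=X^{1/2}Z^{-b}$, where $b$ is a large absolute constant chosen below. Define
\begin{equation}\label{eq:Td}
T_d(X)=\int_{h\in\cF,\ \tau\le Z}\ \sum_{\substack{(g,m,t)\\ m\le Y,\ d\mid mn}}\phi(g)\,w(h^{-1}g)\,\beta\Big(\frac{mn}X\Big)\,\dd h.
\end{equation}
Implied constants may depend on $P$, the $g_p$ and $\beta$, but $C$ remains absolute.

\begin{thm}\label{thm:count}
There are constants $e_P$, depending only on $P$ and tending to $1$ as $P\to\infty$, such that
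\[ T_1(X)\sim\tfrac12e_P\,\kappa\,\widehat\beta\,X\log X. \]
For cubefree $d\le Z^3$ with no prime factor up to $P$, we have
\[ T_d(X)\le C^{\omega(d)}d^{-1}T_1(X)+O(XZ^{-8}). \]
\end{thm}

We need two lemmas. The first is the classical circle method for five variables, with the dependence on parameters recorded.

\begin{lem}\label{lem:circle}
Let $K,W\ge2$. Let $Q$ be a nonsingular integral quadratic form in five variables, with coefficients bounded by $K$. Let $w_1$ be supported in $[-K,K]^5$, with all derivatives of order at most $10$ bounded by $K$. Let $\varphi\colon\Z^5\to[0,1]$ be periodic modulo $q\le K$. Then
\[ \sum_{Q(y)=0}\varphi(y)w_1(y/W)=\mathfrak I\,\mathfrak S\,W^3+O(K^{O(1)}W^{3-1/8}), \]
where $\mathfrak I$ and $\mathfrak S$ are the integrals of $w_1$ and $\varphi$ for the Leray measures on $Q=0$ over $\R$ and $\widehat\Z$.
\end{lem}

\begin{proof}
This is the argument of Birch \cite{Birch} for one quadratic form. Let $S(\alpha)=\sum_y\varphi(y)w_1(y/W)e^{2\pi i\alpha Q(y)}$. Write $\alpha=a/r+\vartheta$ with $\gcd(a,r)=1$, $r\le W$ and $|\vartheta|\le1/(rW)$, and put $r'=r(1+W^2|\vartheta|)$. Split $y$ into classes modulo $q$, remove the weight by partial summation, and apply Weyl differencing. The gradient of $Q$ is an injective integral linear map with entries $O(K)$, so
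\[ |S(\alpha)|^2\ll K^{O(1)}\Big(\sum_{|k|\le K^{O(1)}W}\min(W,\|\alpha k\|_{\R/\Z}^{-1})\Big)^5\ll K^{O(1)}W^{10+\epsilon}r'^{-5}. \]
The set where $r'\le V$ has measure $O(V^2/W^2)$. So the $\alpha$ with $r'>V$ contribute $O(K^{O(1)}W^{3+\epsilon}V^{-1/2})$ to $\int_0^1S$. For the other $\alpha$, split $y$ modulo $qr$ and replace sums by integrals. This changes $S$ by $O(K^{O(1)}W^4V)$, and its integral by $O(K^{O(1)}W^2V^3)$. The resulting normalized Gauss sums are $O(K^{O(1)}r^{-5/2})$, and the oscillatory integrals are $O(K^{O(1)}(1+W^2|\vartheta|)^{-5/2})$. Completing the singular series and integral therefore costs $O(K^{O(1)}W^3V^{-1/2})$. Take $V=W^{2/7}$.
\end{proof}

The second lemma says that few of our lattices are very skew. Let $\lambda_h(m,t)$ be the length, for $\|\cdot\|_h$, of a shortest nonzero vector of $m^{-1/2}L_{m,t}$. This lattice has covolume $\asymp1$.

\begin{lem}\label{lem:skew}
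We have $\sum_{m\sim M}\sum_t\lambda_h(m,t)^{-2}\ll\tau^6M^2(\log2M)^{O(1)}$.
\end{lem}

\begin{proof}
By \eqref{eq:siegel} we have $\|f\|_h\gg\tau^{-3}\|f\|$, so we may work with the fixed norm. A shortest vector of $L_{m,t}$ has the form $uf$, where $f$ has content $1$ and $\|f\|^2\ll M$. Since $uf$ is primitive in $L_{m,t}$, we have $u\mid m$. Given $u$ and $f$, the quotient $m/u$ divides $D(f)$, and for each $m$ there are at most $\sigma(u)$ choices of $t$.

By Lemma \ref{lem:delta}, the terms with $D(f)\ne0$ contribute
\[ \ll M\sum_{u<2M}\frac{\sigma(u)}{u^2}\sum_f\frac{2^{\omega(D(f))}}{\|f\|^2}\ll M^2(\log2M)^{O(1)}. \]
If $D(f)=0$, then $f=l^2l'$ with integral linear forms $l,l'$, and there are $O(M/u)$ choices of $m$. These terms contribute
\[ \ll M^2\sum_u\frac{\sigma(u)}{u^3}\sum_l\frac1{\|l\|^4}\sum_{\|l'\|^2\ll M}\frac1{\|l'\|^2}\ll M^2\log2M.\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{thm:count}}]
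Fix $h$ with $\tau\le Z$. We first compute the product of local densities for a pair $(m,t)$. The real density is
\[ \int w(h^{-1}g)\,\beta\Big(\frac{J(g)}{jmX}\Big)\dd\mu_\infty=\frac12\int_0^\infty\beta\Big(\frac{\lambda^3}{jmX}\Big)\lambda^2\,\dd\lambda=\frac16\widehat\beta jmX. \]
For $p\le P$ the density is \eqref{eq:phip}. For $p>P$, the integral points of the cone have measure $\mathfrak s_p=(1-p^{-4})/(1-p^{-3})$. The substitution $(a_0,pa_1,pa_2,pa_3,p^2a_4)$ multiplies $I$ by $p^2$, so the points of the cone in $\Lambda_{p,t}$ have measure $p^{-3}\mathfrak s_p$. The product of the densities is thus
\begin{equation}\label{eq:expected}
\frac{\widehat\beta X}{6m^2}\,\theta(m,d)\prod_{p\le P}\frac{(1-1/p)\vol G(\Z_p)}{|\Gamma(\xi_p)|}\prod_{p>P}\mathfrak s_p,
\end{equation}
where $\theta(m,d)$ is the relative density of the condition $d\mid mn$.

We claim that
\begin{equation}\label{eq:theta}
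\theta(m,d)\le C^{\omega(d)}\gcd(m,d)/d.
\end{equation}
If $p\mid m$, then after the substitution above, $p\mid n$ means $p\mid a_0a_3$, which has density $O(1/p)$. Suppose $p\nmid m$. The forms modulo $p$ with $I=J=0$ are those with a triple root. The multiples of fourth powers have density $O(p^{-2})$. The others have density $O(1/p)$, and at them the differentials of $I$ and $J$ are independent, as one sees at $x^3y$. So $p^k\mid J$ has density $O(p^{-k})$ for $k=1,2$. This proves \eqref{eq:theta}.

Next we show that replacing each sum over $g$ by \eqref{eq:expected} causes a total error $O(XZ^{-8})$. Consider $m\sim M$ with $M\le Y$, and put $W=(X/M^2)^{1/3}\ge Z^{2b/3}$. The forms counted have $\|g\|_h\ll MW$. Let $\eta<1/20$ be a small positive absolute constant, and take $b=12/\eta$, so that $W^\eta\ge Z^8$. Write $\lambda=\lambda_h(m,t)$.

Suppose first that $\lambda\ge W^{-\eta}$. The lattice $m^{-1}\Lambda_{m,t}$ has covolume $\asymp1$, and by \eqref{eq:wedge} its nonzero vectors have length $\gg\lambda^2$. So the vectors of a reduced basis have lengths between $W^{-O(\eta)}$ and $W^{O(\eta)}$. In this basis $I$ is an integral form with coefficients of size at most $W^{O(\eta)}$, and the congruence conditions have modulus $O(d)$. Lemma \ref{lem:circle} applies with $K\ll W^{O(\eta)}$. For $\eta$ small it gives \eqref{eq:expected} with error $O(W^{3-1/10})$. Over the $O(M^2)$ pairs, the error is $O(XW^{-1/10})$.

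Now suppose that $\lambda<W^{-\eta}$. The lattice $m^{-1/2}L_{m,t}$ has bounded index in its symplectic dual, so its successive minima satisfy $\lambda_1\lambda_4\asymp\lambda_2\lambda_3\asymp1$. It therefore has $O(F^2\lambda^{-2}+F^4)$ nonzero vectors of length at most $F$. By Lemma \ref{lem:lines} and dyadic summation, the sum over $g$ is $O(W^3+W^2\lambda^{-2}\log X)$. The quantity \eqref{eq:expected} is $O(W^3)$. Lemma \ref{lem:skew} gives $\sum\lambda^{-2}\ll M^2Z^7$, so these pairs cause an error
\[ \ll M^2Z^7(W^{3-2\eta}+W^2\log X)\ll XZ^{-9}. \]
Summing over dyadic $M$ gives the total error claimed.

Finally we sum \eqref{eq:expected} over $(m,t)$ and integrate over $h$. Over squarefree $m$ with no prime factor up to $P$,
\[ \sum_{m\le Y}\frac{\sigma(m)}{m^2}\sim\frac12\log X\prod_{p\le P}\Big(1-\frac1p\Big)\prod_{p>P}\Big(1-\frac1{p^3}\Big). \]
With \eqref{eq:tam}, this gives the formula for $T_1$, where $e_P=\prod_{p>P}(1-p^{-4})/\vol G(\Z_p)$. Since $\vol G(\Z_p)=1-p^{-2}$ for large $p$, we have $e_P\to1$. Inserting $\gcd(m,d)$ multiplies the last sum by at most $\sum_{k\mid d}\mu^2(k)\sigma(k)/k\le3^{\omega(d)}$. So \eqref{eq:theta} gives the bound for $T_d$.
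\end{proof}

\section{Sieving}\label{sec:sieve}

In this section we pass from triples to classes, and then from classes to representations.

Let $n_i'$ be the part of $n_i$ made of primes greater than $P$. Call a class over $\Q$ \defi{admissible} if it restricts to $\xi_p$ for every $p\le P$ and has $n_3'=1$. Let $A(X)$ be the number of surjective admissible classes with $n_1'n_2'\le X$.

\begin{prop}\label{prop:classes}
The following statements hold.
\begin{enumerate}
\item[(a)] For squarefree $d\le Z^2$, the number of classes with $n_3=q$, $d\mid n_1n_2$ and $n_1n_2\le X$ is
\[ \ll4^{\omega(q)}X\big(C^{\omega(d)}d^{-1}\log X+(\log X)^{7/10}\big), \]
with an absolute implied constant.
\item[(b)] We have $A(X)\le(e_P\kappa+o(1))X\log X$.
\item[(c)] If some $\xi_p$ is rootless, then $A(X)\ge((1-C/P)e_P\kappa+o(1))X\log X$.
\end{enumerate}
\end{prop}

\begin{proof}
Consider \eqref{eq:Td}, restricted to triples with $mn$ squarefree and integrated over all of $\cF$. By Lemma \ref{lem:data}, these triples lie in admissible classes, have $g$ primitive, and satisfy $(n,m)=(n_1',n_2')$. By the same lemma, \eqref{eq:unfold} and the normalization of $\phi_p$, an admissible class with $n_2'\le Y$ and $d\mid n_1'n_2'$ contributes exactly
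\[ \beta(n_1'n_2'/X)/|\Gamma(\xi)|. \]
The group $\Gamma(\xi)$ is trivial if $\xi$ is surjective. For rootless classes, the region $\tau>Z$ contributes $o(X)$ in total: apply Proposition \ref{prop:crude} with $R^3\asymp XM$ to each dyadic $M\le Y$.

The classes with $n_1'\le Y$ are counted in the same way after applying $\xi\mapsto\xi^*$, which does not change $\kappa$. For large $X$, no class with $n_1'n_2'\asymp X$ has both $n_1',n_2'\le Y$. Those with both $n_1',n_2'>Y$ fill $O(\log Z)$ dyadic boxes, so by Theorem \ref{thm:upper} they number $O(X(\log X)^{7/10})$.

Take $P=3$ and sum over the choices of $\xi_2,\xi_3$. Theorem \ref{thm:count} then gives the bound in (a) for rootless classes with $n_3=1$ and $n_1n_2\asymp X$, for all squarefree $d\le Z^3$. Sum this over dyadic ranges down to $X/Z$, and use Theorem \ref{thm:upper} below that. There are $O(2^{\omega(d)}d^{-1}X\log X)$ relevant values of $J$ modulo cubes, so Lemma \ref{lem:cft} gives (a).

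By (a), the classes with $n_1'n_2'\le\epsilon X$ contribute $O(\epsilon X\log X)$ to $A(X)$. So it suffices to prove (b) and (c) with the smooth weight $\beta$. Part (b) then follows from the formula for $T_1$.

For (c), every triple in $T_1$ lies in a rootless class. We must remove those for which $mn$ is not squarefree or the class is not surjective. Those with $p^2\mid mn$ for some $P<p\le Z$ contribute at most
\[ \sum_{P<p\le Z}T_{p^2}(X)\le\frac CPT_1(X)+O(X). \]
If $p^2\mid mn$ with $p>Z$, then Lemma \ref{lem:data} gives $pn_1'n_2'\mid mn$, so $n_1n_2\ll X/Z$. If the class is rootless but not surjective, then its image is a $2$-group, because it is not contained in $A_4$; hence $n_1n_2=1$.

In both cases we use $\beta(mn/X)\ll(X/mn)^s$. By Lemma \ref{lem:data}, the sum of $(mn)^{-s}$ over the $G(\Z)$-orbits of triples in a class $\xi$ is $O(\Psi(\xi))$. So Corollary \ref{cor:tail} bounds the total contribution of these triples by $O(X)$.
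\end{proof}

We can now state the count with local conditions. For each prime $p$, let $\Sigma_p$ be a nonempty set of representations over $\Q_p$, where membership depends only on the isomorphism class of the restriction to inertia. Assume that for large $p$, the set $\Sigma_p$ contains every representation with $a_p\le1$. Its \defi{mass} is
\[ \mathfrak m(\Sigma_p)=\frac1{24}\sum_{\rho\in\Sigma_p}p^{-a_p(\rho)}, \]
a sum over homomorphisms. For large $p$ it equals $1+2/p+O(p^{-2})$, by the proof of Lemma \ref{lem:mass} below.

\begin{thm}\label{thm:local}
The number of isomorphism classes of surjective representations over $\Q$ that have conductor at most $X$ and lie in $\Sigma_p$ for every $p$ is asymptotic to
\[ \frac16\prod_p\Big(1-\frac1p\Big)^2\mathfrak m(\Sigma_p)\cdot X\log X. \]
\end{thm}

\begin{proof}
An isomorphism class of surjective representations contains $24$ homomorphisms, and a surjective class $\xi$ contains $12$. So we want half the number of pairs consisting of a surjective class and a lift of a fixed representative of it.

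Over $\Q_p$, lifts come in pairs that differ by the unramified quadratic character. Call such a pair an \defi{inertial lift}. The quadratic characters of $\Gal_\Q$ form the group $\bigoplus_p\Hom(\Z_p^\times,\pm1)$. So a global lift is the same as a choice of inertial lift at every $p$, almost all unramified. At $p\ge5$ there are two inertial lifts, with exponents $a_p$ as follows:
\begin{equation}\label{eq:exps}
0,2\ \text{ for type }0;\qquad1,2\ \text{ for types }1,2;\qquad2,2\ \text{ for type }3.
\end{equation}
A local class $\xi_p$ contains $12/|\Gamma(\xi_p)|$ homomorphisms, so
\begin{equation}\label{eq:masslift}
\mathfrak m(\Sigma_p)=\sum_{\xi_p}\frac1{|\Gamma(\xi_p)|}\sum_{\text{inertial lifts in }\Sigma_p}p^{-a_p}.
\end{equation}

Fix a large $P$, and first count the representations with $a_p\le1$ for all $p>P$. By \eqref{eq:exps}, their number is
\[ \frac12\sum A\Big(X\prod_{p\le P}p^{-a_p}\Big), \]
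summed over all choices, for $p\le P$, of $\xi_p$ and an inertial lift in $\Sigma_p$. By \eqref{eq:kappa} and \eqref{eq:masslift},
\begin{equation}\label{eq:partial}
\frac12\sum\kappa\prod_{p\le P}p^{-a_p}=\frac16\prod_{p\le P}\Big(1-\frac1p\Big)^2\mathfrak m(\Sigma_p).
\end{equation}
For large $p$ we have $\mathfrak m(\Sigma_p)<2$, and the unramified rootless classes contribute at least $\frac14$ to it. So the choices in which no $\xi_p$ is rootless make up a proportion of \eqref{eq:partial} that tends to $0$ as $P\to\infty$. By Proposition \ref{prop:classes}(b) and (c), the upper and lower limits of our count divided by $X\log X$ both tend to the stated constant as $P\to\infty$.

It remains to bound the representations with $a_p=2$ for some $p>P$. Let $d_0$ be the product of the primes $p\ge5$ of type $0$ with $a_p=2$, define $d_1$ likewise for types $1$ and $2$, and let $q=n_3$. Then
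\[ d_1\mid n_1n_2,\qquad d_0d_1q>P,\qquad n_1n_2\,d_1d_0^2q^2\le\cond(\rho)\le X. \]
Given $\xi,d_0,d_1$, there are $O(2^{\omega(q)})$ lifts. By Proposition \ref{prop:classes}(a), the terms with $d_1d_0^2q^2\le Z$ contribute
\[ \ll\sum_{d_0,d_1,q}\frac{8^{\omega(q)}X}{d_1d_0^2q^2}\Big(\frac{C^{\omega(d_1)}\log X}{d_1}+(\log X)^{7/10}\Big)\ll\frac{X\log X}{P^{1/2}}+X(\log X)^{4/5}, \]
with absolute implied constants. The other terms have $n_1n_2\le X/Z$. By \eqref{eq:exps}, the sum of $\cond(\rho)^{-s}$ over the lifts of $\xi$ is $O(\Psi(\xi))$. So these terms contribute $O(X)$ by Corollary \ref{cor:tail}. Letting $P\to\infty$ completes the proof.
\end{proof}

\section{The constants}\label{sec:const}

We finish by computing the masses and deducing the results of the introduction. Let $\mathfrak m_p$ be the mass of the set of all representations over $\Q_p$.

\begin{lem}\label{lem:mass}
We have $\mathfrak m_p=1+2/p+4/p^2$ for $p\ne3$, and $\mathfrak m_3=19$. The finite flat representations over $\Q_3$ have mass $4$.
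\end{lem}

\begin{proof}
Let $p\ne3$, so that inertia maps to $\SL_2(\F_3)$. If a homomorphism on inertia extends to a representation, then its extensions form a torsor under its centralizer in $\SL_2(\F_3)$. So each $\SL_2(\F_3)$-conjugacy class of such homomorphisms contributes exactly $p^{-a_p}$.

For $p\ge5$ inertia is tame, and its generator may go to any of the seven conjugacy classes: each element of $\SL_2(\F_3)$ is conjugate to its $p$th power by a matrix of determinant $p$. The identity has $a_p=0$, the two classes of order $3$ have $a_p=1$, and the other four have $a_p=2$.

For $p=2$, put $x=\frac12$. Inertia images of order dividing $6$ come from twisting the three tame classes by quadratic characters of conductors $1,4,8,8$. They contribute $1+2x+3x^4+6x^6$. Otherwise the image has order $4$, $8$ or $24$, and $\rho=E[3]$ for a curve $E$ over $\Q_2$ with potentially good reduction. In these cases the restriction of $\rho$ to inertia and the inertial type of $E$ are both determined by their common kernel, and they have the same conductor. Demb\'el\'e--Freitas--Voight \cite[Table 1]{DFV} list the types that occur. Their conductor exponents are
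\[ \begin{array}{c|c|c}\text{order }4&\text{order }8&\text{order }24\\ \hline 8,8,8,8&5,5,6,6,8,8&3,4,6,6,7,7,7,7\end{array} \]
A type of order $4$ gives one $\SL_2(\F_3)$-class. Each of the others has scalar centralizer, and so gives two. Hence
\[ \mathfrak m_2=1+2x+3x^4+6x^6+4x^8+4(x^5+x^6+x^8)+2(x^3+x^4+2x^6+4x^7)=3, \]
which is again $1+2/p+4/p^2$.

For $p=3$, an isomorphism class has mass $2/|\mathrm{Aut}\,\rho|$. A reducible representation is the twist by a quadratic character $\eta$ of an extension of $\Z/3\Z$ by $\mu_3$, given by an element $k$ of the group $\Q_3^\times/\Q_3^{\times3}$ of order $9$. This yields $4\cdot4$ nonsplit isomorphism classes of mass $1$, and two split ones of mass $\frac12$. An irreducible representation is tame, with inertia acting through the first and third, or the fifth and seventh, powers of a fundamental character of level $2$. Each case gives one isomorphism class, of mass $1$. The total is $16+1+2=19$.

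By \cite[\S2.8]{Serre}, the finite flat ones are the two nonsplit classes with $\eta$ unramified and $k$ a unit, the two split classes, and the first irreducible class. Their mass is $2+1+1=4$.
\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{thm:main}}]
Since $19=9(1+\frac23+\frac49)$, Theorem \ref{thm:local} and Lemma \ref{lem:mass} give the surjective count.

A reducible representation over $\Q$ is given, as above, by a quadratic character $\eta$ and an element $k\in\Q^\times/\Q^{\times3}$. The only coincidences with $k\ne1$ are between $(\eta,k)$ and $(\eta,k^{-1})$, and the pairs with $k=1$ contribute $O(X^{1/2})$. Let $p\ne3$. If $\eta$ is ramified at $p$, then $a_p$ is twice its conductor exponent. If not, then $a_p$ is $0$ or $1$ according as $3\mid v_p(k)$ or not. So the Dirichlet series counting pairs by conductor is
\[ 6\,(1+2\cdot2^{-z}+3\cdot2^{-4z}+6\cdot2^{-6z})\prod_{p\ge5}(1+2p^{-z}+3p^{-2z}). \]
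This is $\zeta(z)^2$ times a series that converges absolutely for $\operatorname{Re}z>\frac12$ and equals $2c_2$ at $z=1$. The reducible count follows.

An irreducible subgroup of $\GL_2(\F_3)$ of order divisible by $3$ contains $\SL_2(\F_3)$. So each remaining representation has image in a Sylow $2$-subgroup, and $a_p\in\{0,2\}$ for $p\ge5$. It is thus unramified outside $6d$ for some $d\le X^{1/2}$. Filtering the Sylow subgroup by a central series with quotients of order $2$ shows that there are $O(C^{\omega(d)})$ such homomorphisms for each $d$. The total is $O(X^{1/2+\epsilon})$.
\end{proof}

\begin{proof}[Proof of Corollary \textup{\ref{cor:hecke}}]
By Theorem \ref{thm:main} we may restrict to surjective representations. By Serre's conjecture \cite{Serre}, now a theorem \cite{KW}, a surjective representation of conductor $N$ arises from a newform of weight $2$ on $\Gamma_0(N)$ if and only if it is finite flat at $3$. Apply Theorem \ref{thm:local} with this condition at $3$, and with $a_p\le1$ at the other primes. We get
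\[ \sum r(N)\sim\frac46\cdot\frac49\prod_{p\ne3}\Big(1-\frac1p\Big)^2\Big(1+\frac2p\Big)\cdot X\log X. \]
The same expression without the factor $\frac46$ is asymptotic to $\sum2^{\omega(N)}$.
\end{proof}

\end{document}
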